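\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\expec}[1]{\left\langle #1 \right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Annealed Green functions without a rate of mixing]{Annealed estimates on the Green functions without a rate of mixing}
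\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gloria and Marahrens bounded all moments of the gradient and of the mixed second gradient of the Green function of a random elliptic operator under a logarithmic Sobolev inequality. We show that these bounds, and the associated Lipschitz estimate, require no rate of convergence in the ergodic theorem. They hold for Lipschitz functions of every isotropic Gaussian field, whatever its covariance. They also hold whenever deviations of a fixed size of spatial averages have superpolynomially small probability, which includes all almost periodic coefficients. When this probability decays like $R^{-\beta}$, we determine the exact range of finite moments of the gradient in terms of a deterministic exponent. For symmetric coefficients in the plane with ellipticity ratio $\lambda$, the range is $p<(2+\beta)/(1-\sqrt\lambda)$ for the gradient and half of this for the mixed second gradient.
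\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Solutions of a uniformly elliptic equation $-\nabla\cdot A\nabla u=0$ with measurable coefficients are H\"older continuous, and their gradients are slightly better than square integrable. The examples of Meyers \cite{Meyers} show that no more is true in general, either at small or at large scales. For periodic coefficients, Avellaneda and Lin \cite{AL} proved that solutions are Lipschitz at large scales, and that the Green function $G$ obeys the same bounds as that of the Laplacian.

\medskip

For stationary random coefficients, Delmotte and Deuschel \cite{DD} obtained the optimal decay of the second moment of $\nabla G$ and of the first moment of the mixed derivative $\nabla\nabla G$. Marahrens and Otto \cite{MO} on the lattice, and Gloria and Marahrens \cite{GM} in the continuum, extended this to all moments under a logarithmic Sobolev inequality (LSI). Later results pass through a random \emph{minimal radius} above which a Lipschitz estimate holds. This radius was introduced by Armstrong and Smart \cite{AS}, and Bella and Giunti \cite{BG} showed how it controls the Green function. Gloria, Neukamm and Otto \cite{GNO} proved that it is finite under ergodicity alone. Bounds on its moments use a rate: algebraic $\alpha$-mixing \cite{AM}, Gaussian fields with algebraically decaying covariance and multiscale functional inequalities \cite{FO,GNO,GNO2}, or concentration for sums \cite{AK}. For almost periodic coefficients, Armstrong and Shen \cite{ASh} assume a Dini-type condition, both for the Lipschitz and for the $W^{1,p}$ estimate. Niu and Zhuge \cite{NZ} obtained the $W^{1,p}$ estimate for quasiperiodic coefficients without such a condition; see also \cite{NWXZ} for Lipschitz estimates in that setting.

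\medskip

This article asks how much mixing the annealed estimates really need. First, we prove the Lipschitz estimate and the Green function bounds of \cite{GM}, with all moments, for two classes of ensembles in which the ergodic theorem may converge arbitrarily slowly; see Theorems~\ref{thm:lip} and~\ref{thm:green}. The first class is defined by a bound on the probability of deviations of \emph{fixed} size. It contains the ensembles of \cite{GM} and all almost periodic ones. The second consists of all isotropic Gaussian ensembles, with no assumption on the decay of the covariance. Second, we show that the estimates are false for general ergodic ensembles, and we find the exact range of moments when deviations are only polynomially unlikely; see Theorem~\ref{thm:range}.

\medskip

The proof does not estimate a minimal radius. Averages of the gradient of harmonic coordinates over nested cubes form a martingale. As long as the equation stays close to one constant-coefficient equation, the variance of this martingale is small, however many scales are crossed. Errors therefore need not be summed over scales, and we only have to count how often the effective matrix changes. We combine this observation with the excess decay in harmonic coordinates of \cite{AL,GNO} and with a stopping-time iteration in the manner of John and Nirenberg \cite{JN}. The comparison of the energy of a cube with that of its subcubes is in the spirit of \cite{AS}.

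\section{Statement of the main results}

\subsection{Notation and assumptions on the coefficient field}

Fix $d\ge2$ and $\lambda\in(0,1]$. Let $\Omega_0$ be the set of matrices $A_0$ with $|A_0\xi|\le|\xi|$ and $\xi\cdot A_0\xi\ge\lambda|\xi|^2$ for all $\xi\in\R^d$. Let $\Omega$ be the set of measurable fields $A:\R^d\to\Omega_0$, with the Borel $\sigma$-algebra of $L^1_{\rm loc}$ convergence. An \emph{ensemble} is a translation-invariant probability measure $\PP$ on $\Omega$, with expectation $\expec{\cdot}$. We write $A^*$ for the transpose and
\[
(v)_r(x):=\Big(\fint_{B_r(x)}|v|^2\Big)^{\frac12},\qquad (v)_r:=(v)_r(0).
\]
A function $u\in H^1(U)$ is $A$-harmonic if $-\nabla\cdot A\nabla u=0$ in $U$. The dyadic numbers are $1,2,4,\dots$ The symbol $\lesssim$ hides constants that do not depend on scales, points, solutions, or the mass $\mu$.

\begin{definition}\label{def:D}
An \emph{observable} is a bounded function $F:\Omega\to\R$ such that $|F(A)-F(A')|\le L\int_{B_L}|A-A'|$ for some $L\ge1$ and all $A,A'$. For $0<\beta\le\infty$, an ensemble satisfies $(\mathrm D_\beta)$ if for every observable $F$, every $\kappa>0$ and every $\beta'<\beta$,
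\[
\PP\Big(\Big|\fint_{B_R}F(A(\cdot+x))\,dx-\expec F\Big|>\kappa\Big)=O(R^{-\beta'})\quad\text{as }R\uparrow\infty .
\]
\qed
\end{definition}

The constant in $O(\cdot)$ may depend on $F$ and $\kappa$ in any way, so no rate is imposed on the typical size of the fluctuations. Since observables are dense in $L^2(\Omega)$, the condition implies ergodicity.

\begin{definition}\label{def:gauss}
An ensemble is \emph{Gaussian} if it is the law of $A(x)=\Phi(g(x))$, where $\Phi:\R\to\Omega_0$ is Lipschitz and $g$ is a centered stationary Gaussian field with continuous covariance $c$. It is \emph{isotropic Gaussian} if in addition $c$ is radial. \qed
\end{definition}

\begin{lemma}\label{lem:examples}
Condition $(\mathrm D_\infty)$ holds for
\begin{itemize}
\item[(i)] every ensemble that satisfies (LSI) in the sense of \cite[Definition~2.1]{GM};
\item[(ii)] the Haar measure on the hull of any uniformly almost periodic field;
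\item[(iii)] every Gaussian ensemble with $c(x)\log|x|\to0$ as $|x|\uparrow\infty$. \qed
\end{itemize}
\end{lemma}

\subsection{Lipschitz-regularity theory}

For $1\le\rho\le\rho'\le\infty$ we define
\begin{equation}\label{eq:Y}
\calY(x;\rho,\rho'):=\sup\frac{(\nabla u)_r(x)}{(\nabla u)_R(x)},\qquad \calY(x):=\calY(x;1,\infty).
\end{equation}
The supremum runs over all finite radii $\rho\le r\le R\le\rho'$ and all non-constant $u$ that are $A$-harmonic or $A^*$-harmonic in $B_R(x)$. The field $\calY\ge1$ is stationary. It is measurable because it is lower semicontinuous in $A$.

\begin{theorem}\label{thm:lip}
Let the ensemble satisfy $(\mathrm D_\infty)$ or be isotropic Gaussian. Then
\begin{equation}\label{eq:moments}
\expec{\calY(0)^p}<\infty\qquad\text{for all }p<\infty.
\end{equation}
Moreover, for every $A\in\Omega$, $s>d$, $\mu\ge0$ and $1\le r\le R$, any solution of $\mu u-\nabla\cdot A\nabla u=f$ in $B_R(x)$ satisfies
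\begin{equation}\label{eq:lip}
(\nabla u)_r(x)\le C(d,\lambda,s)\,\calY(x)\Big((\nabla u)_R(x)+R\Big(\fint_{B_R(x)}|f|^s\Big)^{\frac1s}\Big).
\end{equation}
The same estimate holds for $A^*$. \qed
\end{theorem}

\begin{remark}
This contains the Lipschitz estimate of \cite[Theorem~2.3]{GM}. Let $u$ be a solution in $B_{2R}$, and let $|x|\le R$ and $1\le\ell\le R/2$. Then
\[
\fint_{B_\ell}\frac{|u(x+x')-u(x')|}{|x|}\,dx'\le\int_0^1(\nabla u)_\ell(tx)\,dt .
\]
Estimate \eqref{eq:lip} on $B_{R/2}(tx)$ and Caccioppoli's inequality give the bound of \cite{GM} with the prefactor $C\int_0^1\calY(tx)\,dt$, which does not depend on $R$ or $\mu$. \qed
\end{remark}

\subsection{Bounds on the Green functions}

For $\mu>0$ let $G_\mu(x,y)$ be the Green function of $\mu-\nabla\cdot A\nabla$ on $\R^d$. As in \cite{GM}, we set
\begin{align*}
(\nabla G_\mu)_r(x,y)&:=\Big(\fint_{B_r(x)}|\nabla_{x'}G_\mu(x',y)|^2dx'\Big)^{\frac12},\\
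(\nabla\nabla G_\mu)_r(x,y)&:=\Big(\fint_{B_r(x)}\fint_{B_r(y)}|\nabla_{x'}\nabla_{y'}G_\mu(x',y')|^2dy'dx'\Big)^{\frac12}.
\end{align*}

\begin{theorem}\label{thm:green}
Let the ensemble satisfy $(\mathrm D_\infty)$ or be isotropic Gaussian. For all $\mu>0$, $r\ge1$ and $|x-y|\ge3r$,
\begin{align}
(\nabla G_\mu)_r(x,y)&\le C\,\calY(x)\,\frac{e^{-c\sqrt\mu|x-y|}}{|x-y|^{d-1}},\label{eq:G1}\\
(\nabla\nabla G_\mu)_r(x,y)&\le C\,\calY(x)\calY(y)\,\frac{e^{-c\sqrt\mu|x-y|}}{|x-y|^{d}},\label{eq:G2}
\end{align}
where $c,C>0$ depend only on $d,\lambda$, and the stationary field $\calY$ has finite moments of all orders. The inequalities \eqref{eq:G1} and \eqref{eq:G2} themselves hold for every $A\in\Omega$. \qed
\end{theorem}

The bounds are uniform in $\mu$, so they pass to the limit $\mu\downarrow0$. By Lemma~\ref{lem:examples}(i) they contain the bounds of \cite[Theorem~2.5]{GM}, although our moments depend on the ensemble and not only on its LSI constants. They apply, for instance, to a radial covariance that decays like $1/\log\log|x|$.

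\subsection{The optimal range of moments}

Let $S\subset\Omega_0$ be non-empty, closed and stable under transposition. For $p\ge2$ and $R\ge1$ set
\begin{equation}\label{eq:Hp}
H_p(R):=\sup\fint_{B_R}(\nabla u)_1(x)^p\,dx,\qquad \gamma(p):=\limsup_{R\uparrow\infty}\frac{\log H_p(R)}{\log R}.
\end{equation}
The supremum runs over all $S$-valued fields $A$ and all $A$-harmonic $u$ in $B_{4R}$ with $(\nabla u)_{4R}\le1$. The deterministic exponent $\gamma(p)$ measures the failure of the $W^{1,p}$ estimate. It is convex in $p$ by H\"older's inequality, and $0\le\gamma(p)\le(p-2)d/2$. It is therefore continuous and non-decreasing. For $0<\beta<\infty$ we define
\[
p_*(\beta):=\sup\{p\ge2:\gamma(p)<\beta\}\in(2,\infty],
\]
so that $p<p_*(\beta)$ is equivalent to $\gamma(p)<\beta$. We consider the annealed bounds
\begin{align}
&\sup_{\mu>0}\sup_{|x|\ge3}|x|^{d-1}\expec{(\nabla G_\mu)_1(x,0)^p}^{\frac1p}<\infty,\label{eq:A1}\\
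&\sup_{\mu>0}\sup_{|x|\ge3}|x|^{d}\expec{(\nabla\nabla G_\mu)_1(x,0)^{\frac p2}}^{\frac2p}<\infty.\label{eq:A2}
\end{align}

\begin{theorem}\label{thm:range}
Let $0<\beta<\infty$ and $2\le p<\infty$.
\begin{itemize}
\item[(a)] If $p<p_*(\beta)$, every $S$-valued ensemble with $(\mathrm D_\beta)$ satisfies $\expec{\calY(0)^p}<\infty$. In particular \eqref{eq:A1} and \eqref{eq:A2} hold.
\item[(b)] If $p\ge p_*(\beta)$, there is an $S$-valued ensemble with $(\mathrm D_\beta)$ for which \eqref{eq:A1} fails.
\item[(c)] Let $\lambda<1$ and let $S$ contain all symmetric matrices of $\Omega_0$. Then $p_*(\beta)<\infty$. If $d=2$ and $S$ consists exactly of these matrices, then
\[
p_*(\beta)=\frac{2+\beta}{1-\sqrt\lambda},
\]
and for $p\ge p_*(\beta)$ there is an $S$-valued ensemble with $(\mathrm D_\beta)$ for which \eqref{eq:A2} fails. \qed
\end{itemize}
\end{theorem}

Thus, when $\lambda<1$, condition $(\mathrm D_\infty)$ in Theorems~\ref{thm:lip} and~\ref{thm:green} cannot be replaced by $(\mathrm D_\beta)$ for any finite $\beta$, nor by ergodicity.

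\begin{remark}
We do not know whether \eqref{eq:moments} holds for non-isotropic Gaussian ensembles outside Lemma~\ref{lem:examples}(iii). For $d\ge3$ we have no closed formula for $\gamma$, and we do not prove that the range for \eqref{eq:A2} is optimal. Our results weaken the hypotheses. They do not improve the stretched exponential moments known under algebraic rates \cite{BG,GNO}. \qed
\end{remark}

\section{Structure of the proofs and auxiliary results}

We first measure how close an equation is to a constant-coefficient one on a cube, by a local version of the extended corrector of \cite{GNO}. Let $\calM$ be the compact set of matrices with $\xi\cdot M\xi\ge\lambda|\xi|^2$ and $|M\xi|\le\lambda^{-1}|\xi|$. For a matrix field $\sigma$ we write $(\nabla\cdot\sigma)_j=\sum_k\partial_k\sigma_{jk}$.

\begin{definition}
For a cube $U$ of side $r$ and $M\in\calM$, let
\[
E(U,M;A):=\inf\sum_{i=1}^d\Big\{\frac1r\Big(\fint_U\psi_i^2+|\sigma_i|^2\Big)^{\frac12}+\Big(\fint_U|A(e_i+\nabla\psi_i)-Me_i-\nabla\cdot\sigma_i|^2\Big)^{\frac12}\Big\}.
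\]
The infimum runs over Lipschitz functions $\psi_i$ and Lipschitz skew-symmetric matrix fields $\sigma_i$. We set $\calE(U,M)=\calE(U,M;A):=E(U,M;A)+E(U,M^*;A^*)$. \qed
\end{definition}

This quantity is scale invariant and upper semicontinuous in $A$. If $U'\subset U$ is a cube of side $r'$, then
\begin{equation}\label{eq:E}
\calE(U',M)\le(r/r')^d\,\calE(U,M),\qquad|\calE(U,M)-\calE(U,M')|\le2d|M-M'|.
\end{equation}
We write $\square_r(x):=x+(-2r,2r)^d$ and $\square_r:=\square_r(0)$.

\begin{definition}
Let $\delta>0$ and let $\rho$ be dyadic. We denote by $N_\delta(x,\rho)$ the smallest number of intervals of consecutive scales into which $\{\rho,2\rho,4\rho,\dots\}$ can be partitioned so that each interval $I$
\begin{itemize}
\item either consists of a single scale,
\item or admits a matrix $M_I\in\calM$ with $\calE(\square_r(x),M_I)\le\delta$ for all $r\in I$.
\end{itemize}
If there is no such finite partition, $N_\delta(x,\rho):=\infty$. \qed
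\end{definition}

The core of the article is the following estimate, which makes no assumption on $A$. The constant $K$ does not depend on $p$.

\begin{proposition}\label{prop:core}
There are a dyadic number $b$ and a constant $K>1$, depending only on $d,\lambda$, and for each $1\le p<\infty$ there is $\delta=\delta(d,\lambda,p)>0$, with the following property. For every $A\in\Omega$ and every cube $Q$ of side $b^m$, $m\ge1$,
\begin{equation}\label{eq:core}
\fint_Q\calZ_m^p\le4,\qquad\text{where}\quad\calZ_m(x):=\max_{\rho\le b^m\ \mathrm{dyadic}}K^{-N_\delta(x,\rho)}\calY(x;\rho,b^m).
\end{equation}
Consequently, for every ensemble there is a random variable $\calZ$ with $\expec{\calZ^p}\le4$ such that
\begin{equation}\label{eq:core2}
\calY(0;\rho,\infty)\le\calZ\,K^{N_\delta(0,\rho)}\qquad\text{for all dyadic $\rho$ with }N_\delta(0,\rho)<\infty.
\end{equation}
\qed
\end{proposition}

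By the Cauchy--Schwarz inequality, \eqref{eq:moments} therefore holds as soon as
\begin{equation}\label{eq:criterion}
\expec{e^{tN_\delta(0,1)}}<\infty\qquad\text{for all }t,\delta>0.
\end{equation}

The proposition is proved by iterating a one-step estimate. For a cube $Q$, let $3Q$ be the concentric cube of triple side, and let
\[
[v]_Q:=\fint_Qv,\qquad\|v\|_Q:=\Big(\fint_{3Q}|v|^2\Big)^{\frac12}.
\]
The \emph{children} of $Q$ are the $b^d$ congruent subcubes that partition it. Given $Q$ and $\xi\in\R^d$, let $\Psi_\xi$ be the $A$-harmonic function in $3Q$ with boundary values $\xi\cdot x$. The energy estimate gives $\|\nabla\Psi_\xi\|_Q\le\lambda^{-1}|\xi|$.

\begin{lemma}\label{lem:step}
There is $K_1=K_1(d,\lambda)$ such that for every integer $b\ge4$ and every $\eta>0$ there is $\delta_1(\eta)=\delta_1(d,\lambda,b,\eta)>0$ with the following property. If $\calE(3Q,M)\le\delta_1(\eta)$, then for every child $Q'$ of $Q$ and every $A$-harmonic $u$ in $3Q$,
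\begin{align}
|[\nabla u]_{Q'}|&\le K_1\|\nabla u\|_Q,\label{eq:s1}\\
\|\nabla u\|_{Q'}&\le\lambda^{-1}|[\nabla u]_{Q'}|+K_1b^{-1}\|\nabla u\|_Q,\label{eq:s2}\\
[\nabla u]_{Q'}\cdot M[\nabla u]_{Q'}&\le[\nabla u\cdot A\nabla u]_{Q'}+\eta\|\nabla u\|_Q^2.\label{eq:s3}
\end{align}
In addition, for every unit vector $e$,
\begin{equation}\label{eq:s4}
|[\nabla\Psi_e]_Q-e|+|[A\nabla\Psi_e]_Q-Me|+|[\nabla\Psi_e\cdot A\nabla\Psi_e]_Q-e\cdot Me|\le\eta.
\end{equation}
\qed
\end{lemma}

The next lemma, a form of qualitative homogenization, links $\calE$ to averages of observables.

\begin{lemma}\label{lem:corr}
Let the ensemble be ergodic, with homogenized matrix $\bar A$. Then $\bar A\in\calM$. For every $\kappa>0$ there are $\Lambda\ge1$ and an observable $F\ge0$ with $\expec F\le\kappa^2$ such that for all $A,A'\in\Omega$ and $r\ge1$,
\begin{equation}\label{eq:corr}
\calE(\square_r,\bar A;A')\le\frac\Lambda r+\Big(\fint_{B_{3dr}}F(A(\cdot+x))\,dx\Big)^{\frac12}+\Lambda\Big(\fint_{\square_r}|A'-A|^2\Big)^{\frac12}.
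\end{equation}
\qed
\end{lemma}

\begin{remark}
For a uniformly almost periodic field, averages of observables converge uniformly over the hull. By \eqref{eq:corr}, $N_\delta(x,1)$ is then bounded in $x$ for every $\delta$. Hence \eqref{eq:core} gives the deterministic estimate
\[
\fint_{B_R}(\nabla u)_1(x)^p\,dx\lesssim(\nabla u)_{2R}^p
\]
for all $p<\infty$, $R\ge1$ and $A$-harmonic $u$ in $B_{2R}$. This is the interior large-scale $W^{1,p}$ estimate, without the Dini condition of \cite{ASh} and without the quasiperiodicity of \cite{NZ}. \qed
\end{remark}

For Theorem~\ref{thm:range} we also need to move the supremum over solutions in \eqref{eq:Hp} inside the integral.

\begin{lemma}\label{lem:sup}
Let $p\ge2$ and $\gamma'>\gamma(p)$. For all $r\ge1$, and uniformly over $S$-valued fields $A$,
\[
\fint_{B_r}\calY(x;1,2r)^p\,dx\lesssim r^{\gamma'}.
\]
\qed
\end{lemma}

\section{Proof of the Lipschitz regularity theory}

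\subsection{Proof of Proposition~\ref{prop:core}}

The fields $\calZ_m$ are stationary and increase with $m$. So \eqref{eq:core2} follows from \eqref{eq:core} with $\calZ:=\sup_m\calZ_m(0)$. Since $N_\delta$ is unchanged by transposition, it suffices to prove \eqref{eq:core} with $2$ in place of $4$ when only $A$-harmonic functions are allowed in \eqref{eq:Y}.

Fix a dyadic $b\ge4$ with $K_1b^{-1}(1+6K_1/\lambda)\le\frac12$. Let $\eta\le\frac12$, to be chosen in Step~5, and set $\delta_1:=\delta_1(\eta)$. In this proof, cubes are half-open and are obtained from the given cube of side $b^m$ by passing repeatedly to children, down to side $1$.

\step{1} Successors of a cube.

\noindent Let $Q$ have side larger than $1$, and let $M_Q$ minimize $\calE(3Q,\cdot)$ over $\calM$. We call $Q$ \emph{good} if $\calE(3Q,M_Q)\le\delta_1$. If $Q$ is not good, its \emph{successors} are its children.

If $Q$ is good, let $\Psi_\xi$ be associated with $Q$, and for $Q'\subset Q$ define the matrix $P_{Q'}$ by $P_{Q'}\xi:=[\nabla\Psi_\xi]_{Q'}$. By \eqref{eq:s4}, $|P_Q-\Id|\le\eta$. The successors of $Q$ are then the maximal cubes $Q'\subsetneq Q$ for which at least one of the following holds:
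\[
|P_{Q'}-\Id|>\tfrac12,\qquad\calE(3Q',M_Q)>\delta_1,\qquad Q'\text{ has side }1.
\]
A successor that satisfies the first condition is called \emph{tilted}. In all cases the successors partition $Q$.

\step{2} Lipschitz estimate between a cube and its successors.

\noindent Let $Q=Q_0\supset\dots\supset Q_n$ be a chain of children that ends at a successor of $Q$. We claim that for $0\le j\le k\le n$ and every $A$-harmonic $u$ in $3Q_j$,
\begin{equation}\label{eq:tree}
\|\nabla u\|_{Q_k}\le K_2\|\nabla u\|_{Q_j},\qquad K_2=K_2(d,\lambda)\ge1.
\end{equation}
Passing to a child costs at most $b^{d/2}$, so we may assume that $Q$ is good and $k<n$. For every $k<n$, Lemma~\ref{lem:step} applies to $Q_k$ and $|P_{Q_k}-\Id|\le\frac12$. By \eqref{eq:s2} and induction,
\begin{equation}\label{eq:Psi}
\|\nabla\Psi_\xi\|_{Q_k}\le3\lambda^{-1}|\xi|\qquad\text{for }k<n.
\end{equation}
For $j\le k<n$ set $\xi_k:=P_{Q_k}^{-1}[\nabla u]_{Q_k}$, $w_k:=u-\Psi_{\xi_k}$ and $X_k:=\|\nabla w_k\|_{Q_k}$. Then $[\nabla w_k]_{Q_k}=0$ and $|\xi_j|+X_j\lesssim\|\nabla u\|_{Q_j}$.

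Let $k+1<n$. Since $P_{Q_{k+1}}(\xi_{k+1}-\xi_k)=[\nabla w_k]_{Q_{k+1}}$, estimate \eqref{eq:s1} gives $|\xi_{k+1}-\xi_k|\le2K_1X_k$. Applying \eqref{eq:s2} to $w_{k+1}$ and using \eqref{eq:Psi}, we get
\[
X_{k+1}\le K_1b^{-1}\|\nabla w_{k+1}\|_{Q_k}\le K_1b^{-1}(1+6K_1/\lambda)X_k\le\tfrac12X_k.
\]
Summing the geometric series yields $|\xi_k|+X_k\lesssim\|\nabla u\|_{Q_j}$. Together with \eqref{eq:Psi}, this proves \eqref{eq:tree}.

\step{3} Tilted successors are rare.

\noindent We claim that for a good cube $Q$,
\begin{equation}\label{eq:rare}
\sum_{Q'\text{ tilted}}|Q'|\le K_3\eta|Q|,\qquad K_3=K_3(d,\lambda).
\end{equation}
Let $M=M_Q$ and $|e|=1$. For each successor $Q'$ we apply \eqref{eq:s3} to $\Psi_e$ in the parent of $Q'$, where \eqref{eq:Psi} holds. Summing over all successors and using \eqref{eq:s4}, we obtain
\[
\sum_{Q'}\frac{|Q'|}{|Q|}P_{Q'}e\cdot MP_{Q'}e\le[\nabla\Psi_e\cdot A\nabla\Psi_e]_Q+9\lambda^{-2}\eta\le e\cdot Me+C\eta.
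\]
On the other hand, $\sum_{Q'}\frac{|Q'|}{|Q|}P_{Q'}e=P_Qe$ is within $\eta$ of $e$. Expanding the square therefore gives
\[
\lambda\sum_{Q'}\frac{|Q'|}{|Q|}|P_{Q'}e-e|^2\le\sum_{Q'}\frac{|Q'|}{|Q|}(P_{Q'}e-e)\cdot M(P_{Q'}e-e)\le C\eta.
\]
We sum over $e=e_1,\dots,e_d$, and \eqref{eq:rare} follows from Chebyshev's inequality.

\step{4} The other successors are counted by $N_\delta$.

\noindent Let $Q^0$ be the given cube. Each $x\in Q^0$ determines a chain $Q^0\supset Q^1\supset\dots\supset Q^{n(x)}\ni x$ of successors that ends at a unit cube. For $n\le n(x)$, let $D_n(x)$ be the number of tilted cubes among $Q^1,\dots,Q^n$. Choose $\delta$ such that
\[
2^d\delta\le\min\{\tfrac12\delta_1,\ \delta_1(\eta')\},\qquad\eta':=\frac{\delta_1}{8d}.
\]
Let $\rho\le b^m$ be dyadic with $N:=N_\delta(x,\rho)<\infty$, and let $n$ be the last index for which $Q^n$ has side at least $\rho$. We claim that
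\begin{equation}\label{eq:count}
D_n(x)\ge n-N.
\end{equation}
Take an optimal partition of the scales. Suppose that the sides of $Q^i$ and $Q^{i+1}$ lie in the same interval $I$. A cube $Q'\ni x$ of side $r$ satisfies $3Q'\subset\square_r(x)$. Hence \eqref{eq:E} gives
\[
\calE(3Q^i,M_I)\le2^d\delta,\qquad\calE(3Q^{i+1},M_I)\le2^d\delta.
\]
In particular $Q^i$ is good and $\calE(3Q^i,M_{Q^i})\le2^d\delta$. Estimate \eqref{eq:s4}, with $\eta'$ in place of $\eta$, applies to both matrices and yields $|M_{Q^i}-M_I|\le2\eta'$. By \eqref{eq:E},
\[
\calE(3Q^{i+1},M_{Q^i})\le\tfrac12\delta_1+4d\eta'=\delta_1.
\]
So $Q^{i+1}$ is tilted unless it has side $1$. At most $N-1$ steps of the chain change interval, and at most one reaches side $1$. This proves \eqref{eq:count}.

\step{5} Conclusion.

\noindent Let $\e:=(4K_2^p)^{-1}$ and choose $\eta$ such that $K_3\eta\le\e$. Set $W_n(x):=\e^{-D_n(x)}$ if $n\le n(x)$, and $W_n(x):=0$ otherwise. The function $W_n$ is constant on each cube of generation $n$, so \eqref{eq:rare} gives $\int W_{n+1}\le2\int W_n$. Thus
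\[
W:=\sum_{n\ge0}4^{-n}W_n\quad\text{satisfies}\quad\fint_{Q^0}W\le2.
\]
With $n$ and $N$ as in Step~4, \eqref{eq:count} implies
\[
K_2^{pn}=4^{-n}\e^{-n}\le\e^{-N}W(x)\le(4K_2)^{pN}W(x).
\]

Using \eqref{eq:tree} at most $n+1$ times, we have $\|\nabla u\|_{Q''}\le K_2^{n+1}\|\nabla u\|_{Q'}$ whenever $x\in Q''\subset Q'$, the side of $Q''$ is at least $\rho$, and $u$ is $A$-harmonic in $3Q'$. Given $\rho\le r\le R\le b^m$, let $Q''\ni x$ be the smallest cube of side at least $r$, so that $B_r(x)\subset3Q''$. Let $Q'\ni x$ be the largest cube of side at most $R/(2\sqrt d)$, so that $3Q'\subset B_R(x)$. If $Q'$ does not exist or is smaller than $Q''$, then $R\lesssim r$ and the ratio in \eqref{eq:Y} is bounded by a constant. In all cases, for some $K_4=K_4(d,\lambda)\ge1$,
\[
\calY(x;\rho,b^m)\le K_4K_2^{n+1}\le W(x)^{\frac1p}(4K_4K_2^2)^N,
\]
where we used $N\ge1$. This is \eqref{eq:core} with $K:=4K_4K_2^2$. \qed

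\subsection{Proof of Theorem~\ref{thm:lip}}

We verify \eqref{eq:criterion} under $(\mathrm D_\infty)$ in Step~1, and for isotropic Gaussian ensembles in Steps~2--4. Step~5 proves \eqref{eq:lip}.

\step{1} Ensembles that satisfy $(\mathrm D_\beta)$.

\noindent Let $0<\beta\le\infty$. Lemma~\ref{lem:corr} with $\kappa=\delta/4$ and $A'=A$ gives, for all $\delta>0$ and $\beta'<\beta$,
\begin{equation}\label{eq:tail}
\PP\big(\calE(\square_r,\bar A)>\delta\big)=O(r^{-\beta'}).
\end{equation}
Let $\calR(x)$ be the smallest dyadic number such that $\calE(\square_r(x),\bar A)\le\delta$ for all dyadic $r\ge\calR(x)$. Summing \eqref{eq:tail} over dyadic scales shows that $\PP(\calR(0)>r)=O(r^{-\beta'})$. By definition,
\begin{equation}\label{eq:NR}
N_\delta(0,\calR(0))=1,\qquad N_\delta(0,1)\le1+\log_2\calR(0).
\end{equation}
For $\beta=\infty$ this proves \eqref{eq:criterion}.

\step{2} Cameron--Martin functions of an isotropic field.

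\noindent We may assume that $c(0)\le1$. Write the Gaussian field as $g+m$, where $m$ is an independent random constant and the spectral measure $\nu$ of $g$ does not charge the origin. Being rotation invariant, $\nu$ has no atoms, so $g$ is ergodic. The Cameron--Martin space $\calH$ of $g$ consists of the real functions
\[
h(x)=\int e^{i\xi\cdot x}\hat h(\xi)\,\nu(d\xi),\qquad\|h\|_\calH=\|\hat h\|_{L^2(\nu)}.
\]
Decompose $h=\sum_{j\ge0}h_j$ according to the shells $\Sigma_0:=\{|\xi|>1\}$ and $\Sigma_j:=\{2^{-j}<|\xi|\le2^{1-j}\}$ for $j\ge1$. Set $v_j:=\nu(\Sigma_j)$ and $t_j:=\|h_j\|_\calH$, and define
\[
m_k:=\sum_{j>k}h_j(0),\qquad o_k:=\Big(\fint_{\square_{2^k}}|h-m_k|^2\Big)^{\frac12}.
\]
We claim that there is a function $\omega(k_0)\to0$ as $k_0\uparrow\infty$, independent of $h$, such that for every increasing sequence $k_0\le k_1<k_2<\dots$,
\begin{equation}\label{eq:var}
\sum_{k\ge k_0}o_k^2+\sum_{l\ge1}|m_{k_{l+1}}-m_{k_l}|^2\le\omega(k_0)\|h\|_\calH^2.
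\end{equation}

Since $|h_j|\le\sqrt{v_j}\,t_j$, the Cauchy--Schwarz inequality bounds the second sum by $\|h\|_\calH^2\sum_{j>k_0}v_j$. We turn to the first sum. For $j>k$ we have $|\nabla h_j|\le2^{1-j}\sqrt{v_j}\,t_j$, and so $|h_j-h_j(0)|\lesssim2^{k-j}\sqrt{v_j}\,t_j$ on $\square_{2^k}$.

For $j\le k$, let $c_j(x):=\int_{\Sigma_j}e^{i\xi\cdot x}\nu(d\xi)$. The Fourier transform of the uniform measure on the unit sphere is $O(|x|^{-1/2})$ because $d\ge2$. Isotropy thus gives $|c_j(x)|\lesssim v_j(2^{-j}|x|)^{-1/2}$. For every test function $\zeta$,
\begin{equation}\label{eq:CM}
\Big|\int\zeta h_j\Big|^2\le t_j^2\iint\zeta(x)\zeta(y)c_j(x-y)\,dx\,dy .
\end{equation}
By Young's convolution inequality and duality,
\[
\fint_{\square_{2^k}}h_j^2\lesssim t_j^2\fint_{\square_{2^{k+1}}}|c_j|\lesssim2^{(j-k)/2}v_jt_j^2.
\]
Altogether $o_k\lesssim\sum_j2^{-|k-j|/4}\sqrt{v_j}\,t_j$, whence
\[
\sum_{k\ge k_0}o_k^2\lesssim\|h\|_\calH^2\,\sup_j\big(2^{-(k_0-j)_+/4}v_j\big).
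\]
Since $\sum_jv_j\le1$, the supremum tends to $0$ as $k_0\uparrow\infty$. This proves \eqref{eq:var}.

\step{3} Typical realizations.

\noindent Fix $\delta>0$. We construct a set $\mathcal G$ of realizations of $g$ with probability at least $\frac12$, and numbers $k_*$ and $\kappa>0$, with the following property. For each $a\in\R$ there is $M(a)\in\calM$ such that for all $g\in\mathcal G$, all $k\ge k_*$ and every function $h$,
\begin{equation}\label{eq:typical}
\fint_{\square_{2^k}}|h-a|^2\le4\kappa^2\quad\Longrightarrow\quad\calE\big(\square_{2^k},M(a);\Phi(g+h)\big)\le\delta.
\end{equation}

Let $\mathcal K$ be the closure of $\{\Phi(\cdot+a):a\in\R\}$ for the distance $\sup_s|\Theta(s)-\Theta'(s)|/(1+|s|)$. It is compact by the Arzel\`a--Ascoli theorem. For each $\Theta\in\mathcal K$, apply Lemma~\ref{lem:corr} with parameter $\delta/4$ to the ergodic ensemble $\Theta(g)$. This gives $\bar A_\Theta$, $\Lambda_\Theta$ and $F_\Theta$. Cover $\mathcal K$ by finitely many balls, with centers $\Theta_i$ and radii $\delta/(12\Lambda_{\Theta_i})$.

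By the ergodic theorem there are $k_*$ and a set $\mathcal G$ of probability at least $\frac12$ on which the following holds for all $r=2^k\ge2^{k_*}$. First, $\fint_{\square_r}(1+|g|)^2\le9$. Second, for each $i$, the first two terms on the right of \eqref{eq:corr}, taken for $A=\Theta_i(g)$, add up to at most $\delta/2$.

Given $a$, choose $i$ such that $\Phi(\cdot+a)$ lies in the $i$-th ball, and set $M(a):=\bar A_{\Theta_i}$. For $A'=\Phi(g+h)$, with $h$ as in \eqref{eq:typical}, the last term of \eqref{eq:corr} is at most $\delta/4+2\kappa\Lambda_{\Theta_i}\mathrm{Lip}(\Phi)$. This proves \eqref{eq:typical} for $\kappa$ small enough.

\step{4} Proof of \eqref{eq:criterion} for isotropic Gaussian ensembles.

\noindent Let $k_0\ge k_*$, $g\in\mathcal G$, $h\in\calH$ and $m\in\R$. We partition the scales $2^k$ as follows. Each $k<k_0$ forms an interval by itself. Suppose that a new interval starts at $k\ge k_0$. If $o_k>\kappa$, it consists of $k$ alone. Otherwise it continues as long as $o_{k'}\le\kappa$ and $|m_{k'}-m_k|\le\kappa$.

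By \eqref{eq:typical}, applied to $h+m$ and $a=m_k+m$, this partition is admissible for the field $\Phi(g+h+m)$. Each finite interval beyond $k_0$ either is an index with $o_k>\kappa$, or is followed by such an index, or is ended by an increment of $m_k$ larger than $\kappa$. Hence \eqref{eq:var} gives
\[
N_\delta(0,1)\le k_0+1+2\kappa^{-2}\omega(k_0)\|h\|_\calH^2\qquad\text{for the field }\Phi(g+h+m).
\]
The Gaussian isoperimetric inequality \cite{Borell} states that if $\mathcal G$ has probability at least $\frac12$, then $\mathcal G+\{\|h\|_\calH\le t\}$ has inner probability at least $1-e^{-t^2/2}$. Therefore
\[
\PP\big(N_\delta(0,1)>k_0+1+2\kappa^{-2}\omega(k_0)t^2\big)\le e^{-t^2/2}\qquad\text{for all }t>0.
\]
Since $\kappa$ does not depend on $k_0$ and $\omega(k_0)\to0$, all exponential moments of $N_\delta(0,1)$ are finite.

\step{5} Proof of \eqref{eq:lip}.

\noindent We may take $x=0$ and $r\le R/4$. Denote by $J$ the bracket on the right of \eqref{eq:lip}. We first show that $\tilde f:=f-\mu u$ satisfies
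\begin{equation}\label{eq:mass}
R\Big(\fint_{B_{R/2}}|\tilde f|^s\Big)^{\frac1s}\lesssim J.
\end{equation}
Write $u=u_1+u_2$, where $u_1\in H^1_0(B_R)$ solves the equation with right-hand side $f$. Testing with $u_1$ gives $(\nabla u_1)_R\lesssim J$. Testing with truncations of $|u_1|^{s-2}u_1$ gives $\mu\|u_1\|_{L^s(B_R)}\le\|f\|_{L^s(B_R)}$. The function $u_2$ solves the homogeneous equation. Testing with $\chi^2u_2$ for a cut-off $\chi$ gives $\mu\|\chi u_2\|_{L^2}\le2\||\nabla\chi|\nabla u_2\|_{L^2}$. As $|u_2|$ is a subsolution of $-\nabla\cdot A\nabla$, local boundedness yields
\[
\mu\sup_{B_{R/2}}|u_2|\lesssim\mu(u_2)_{3R/4}\lesssim R^{-1}(\nabla u_2)_R\lesssim R^{-1}J.
\]
This proves \eqref{eq:mass}.

Let $R_k:=2^{-k}R$, and let $n$ be such that $R_{n+1}<r\le R_n$. For $1\le k\le n$, let $v_k\in H_0^1(B_{R_k})$ solve $-\nabla\cdot A\nabla v_k=\tilde f$. By \eqref{eq:mass}, $(\nabla v_k)_{R_k}\lesssim2^{-k(1-d/s)}J$. On $B_r$ we have
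\[
u=(u-v_1)+\sum_{k=1}^{n-1}(v_k-v_{k+1})+v_n .
\]
Here $u-v_1$ is $A$-harmonic in $B_{R_1}$ and $v_k-v_{k+1}$ is $A$-harmonic in $B_{R_{k+1}}$. The definition of $\calY$ therefore gives $(\nabla u)_r\lesssim\calY(0)J\sum_{k\ge0}2^{-k(1-d/s)}$, which is \eqref{eq:lip}. \qed

\section{Proofs of the estimates on the Green functions}

We use the following standard facts; see \cite[Definition~3.1]{GM} and \cite{GO}. For every $A\in\Omega$, the function $G_\mu(x,\cdot)$ is the Green function of the transposed operator, and for all $R>0$,
\begin{equation}\label{eq:annulus}
\Big(\fint_{R<|x-y|\le2R}|\nabla_xG_\mu|^2dx\Big)^{\frac12}+\Big(\fint_{R<|x-y|\le2R}|\nabla_yG_\mu|^2dy\Big)^{\frac12}\lesssim R^{1-d}e^{-c\sqrt\mu R}.
\end{equation}
Off the diagonal, $\nabla_yG_\mu$ solves the homogeneous equation in $x$, and $\nabla_xG_\mu$ solves the transposed one in $y$. This is seen by mollifying in the other variable.

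\subsection{Proof of Theorem~\ref{thm:green}}

Let $R:=|x-y|/3\ge r$. Estimate \eqref{eq:G1} follows from \eqref{eq:lip}, applied to $G_\mu(\cdot,y)$ in $B_R(x)$, and from \eqref{eq:annulus}.

For \eqref{eq:G2}, apply \eqref{eq:lip} to $\nabla_{y'}G_\mu(\cdot,y')$ in $B_R(x)$ and integrate the square over $y'\in B_r(y)$. Then apply \eqref{eq:lip} for $A^*$ to $\nabla_{x'}G_\mu(x',\cdot)$ in $B_R(y)$ and integrate the square over $x'\in B_R(x)$. This gives
\[
(\nabla\nabla G_\mu)_r(x,y)\lesssim\calY(x)\calY(y)(\nabla\nabla G_\mu)_R(x,y).
\]
By Caccioppoli's inequality in $x'$ and \eqref{eq:annulus},
\[
(\nabla\nabla G_\mu)_R(x,y)\lesssim R^{-1}\Big(\fint_{B_{3R/2}(x)}\fint_{B_R(y)}|\nabla_{y'}G_\mu|^2dy'dx'\Big)^{\frac12}\lesssim R^{-d}e^{-c\sqrt\mu R}.
\]
The moments of $\calY$ are bounded by \eqref{eq:moments}. \qed

\subsection{Proof of Theorem~\ref{thm:range}}

We split the proof into six steps.

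\step{1} Proof of (a).

\noindent Choose $p_1>p$ and $\gamma',\beta'$ with $\gamma(p_1)<\gamma'<\beta'<\beta$, and define $p_2$ by $\frac1p=\frac1{p_1}+\frac1{p_2}$. Let $\delta$ and $\calZ$ be given by Proposition~\ref{prop:core} for the exponent $p_2$, and let $\calR$ be as in \eqref{eq:NR}. Then
\[
\calY(0)\le\calY(0;1,\calR(0))\,\calY(0;\calR(0),\infty)\le K\calZ\,\calY(0;1,\calR(0)).
\]
By H\"older's inequality, it remains to bound the $p_1$-th moment of the last factor.

Let $r$ be dyadic. If $\calR(x)=2r$ for some $x\in B_r$, then $\calE(\square_r(x),\bar A)>\delta$, and so $\calE(\square_{2r},\bar A)>2^{-d}\delta$ by \eqref{eq:E}. The latter event does not depend on $x$. Stationarity, Lemma~\ref{lem:sup} and \eqref{eq:tail} thus give
\[
\expec{\mathbf 1_{\calR(0)=2r}\,\calY(0;1,2r)^{p_1}}=\expec{\fint_{B_r}\mathbf 1_{\calR(x)=2r}\,\calY(x;1,2r)^{p_1}dx}\lesssim r^{\gamma'-\beta'}.
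\]
This is summable over dyadic $r$, so $\expec{\calY(0)^p}<\infty$. The bounds \eqref{eq:A1} and \eqref{eq:A2} follow from \eqref{eq:G1}, \eqref{eq:G2} and the Cauchy--Schwarz inequality.

\step{2} A family of ensembles that satisfy $(\mathrm D_\beta)$.

\noindent Suppose we are given increasing radii $R_n\ge2^n$, weights $0<w_n\le R_n^{-\beta+o(1)}$, $S$-valued fields $A_n$ on $B_{4R_n}$, and a matrix $A_0\in S$. For $n\ge1$ take independent Poisson processes of intensity $w_nR_n^{-d}$. To each point $z$ of the $n$-th process attach the ball $B_{4R_n}(z)$, said to be of type $n$. We \emph{keep} a ball if it meets no other ball of equal or higher type, so that kept balls are disjoint. Set $A:=A_n(\cdot-z)$ on each kept ball $B_{4R_n}(z)$, and $A:=A_0$ elsewhere.

The expected number of balls of type at least $n$ that meet a given ball of radius $4R_n$ is at most $C\sum_jw_j<\infty$. By Mecke's formula, the centers of kept balls of type $n$ therefore have intensity at least $c_0w_nR_n^{-d}$, with $c_0>0$ independent of $n$.

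We check $(\mathrm D_\beta)$. Let $F$ be an observable, let $0<\theta<1$, and set $\rho:=R^{1-\theta}$ with $R$ large. Let $A^\rho$ be the field built only from the types with $R_n\le\rho$. It is stationary with range of dependence $O(\rho)$. It coincides with $A$ on $B_{R+L}$ unless a ball with $R_n>\rho$ meets $B_{R+L+8\rho}$. The probability of that event is at most
\[
C\sum_{R_n>\rho}w_n(1+R/R_n)^d\le R^{d\theta}\rho^{-\beta+o(1)}.
\]
The same argument on $B_L$ shows that $\expec{F(A^\rho)}-\expec{F(A)}\to0$.

Cut $B_R$ along a grid of cubes of side $\rho$. The average of $F(A^\rho(\cdot+x))$ over $B_R$ then splits into boundedly many sums, each made of $O(R^{d\theta})$ independent terms of size $O(R^{-d\theta})$. By Hoeffding's inequality, it deviates from its mean by $\kappa/2$ with probability $O(e^{-cR^{d\theta}})$. The probability in Definition~\ref{def:D} is thus at most $R^{-\beta+(d+\beta)\theta+o(1)}$. As $\theta$ is arbitrary, $(\mathrm D_\beta)$ holds.

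\step{3} The bound \eqref{eq:A1} controls harmonic functions.

\noindent For $R\ge16$, let $Y_R$ be the supremum of $(\nabla u)_1$ over all $A$-harmonic $u$ in $B_R$ with $(\nabla u)_R\le1$. We claim that \eqref{eq:A1} implies
\begin{equation}\label{eq:converse}
\sup_{R\ge16}\expec{Y_R^p}<\infty.
\end{equation}
Take such a function $u$ with mean zero, and a cut-off $\chi$ for $B_{R/2}$ in $B_{3R/4}$. For $x\in B_1$,
\[
u(x)=w_\mu(x)+\int\big(u\,\nabla_yG_\mu(x,y)\cdot A\nabla\chi-G_\mu(x,y)\nabla\chi\cdot A\nabla u\big)\,dy,
\]
where $w_\mu\in H^1(\R^d)$ solves $\mu w_\mu-\nabla\cdot A\nabla w_\mu=\mu\chi u$. The energy estimate gives $\|\nabla w_\mu\|_{L^2}\lesssim\sqrt\mu R^{1+d/2}$. We differentiate in $x$, and use Poincar\'e's inequality for $u$ and Caccioppoli's inequality for $y\mapsto\nabla_xG_\mu(x,y)$. This yields
\[
Y_R\lesssim R^{d-1}\Big(\fint_{R/4<|y|<R}(\nabla G_\mu)_1(0,y)^2dy\Big)^{\frac12}+\sqrt\mu R^{1+d/2}.
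\]
We take the $p$-th moment, use Jensen's inequality, stationarity and \eqref{eq:A1}, and let $\mu\downarrow0$. This proves \eqref{eq:converse}.

\step{4} Proof of (b).

\noindent Since $\gamma(p)\ge\beta$, there are increasing radii $R_n\ge2^n$ with $H_p(R_n)\ge R_n^{\beta-1/n}$. Choose $S$-valued fields $A_n$ and $A_n$-harmonic functions $u_n$ in $B_{4R_n}$ such that
\[
(\nabla u_n)_{4R_n}\le1,\qquad\fint_{B_{R_n}}(\nabla u_n)_1(x)^p\,dx\ge\tfrac12H_p(R_n).
\]
Apply Step~2 with $w_n:=n/H_p(R_n)$. If a kept ball of type $n$ has its center $z$ in $B_{R_n}$, then $u_n(\cdot-z)$ is $A$-harmonic in $B_{3R_n}$, and so $Y_{3R_n}\gtrsim(\nabla u_n)_1(-z)$. There is at most one such ball. Hence
\[
\expec{Y_{3R_n}^p}\gtrsim w_nR_n^{-d}\int_{B_{R_n}}(\nabla u_n)_1(-z)^p\,dz\gtrsim n.
\]
By Step~3, \eqref{eq:A1} fails.

\step{5} The value of $p_*(\beta)$.

\noindent Let $\lambda<1$, let $\hat x:=x/|x|$, and let $\alpha\in(0,1)$ solve $\alpha(\alpha+d-2)=\lambda(d-1)$. As in \cite{Meyers}, the function $|x|^{\alpha-1}x_1$ is harmonic for the field
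\[
A_\circ(x):=\hat x\otimes\hat x+\lambda(\Id-\hat x\otimes\hat x).
\]
Keeping only the contribution of $x\in B_1$ in \eqref{eq:Hp}, we find $\gamma(p)\ge p(1-\alpha)-d$. Thus $p_*(\beta)\le(d+\beta)/(1-\alpha)<\infty$.

Now let $d=2$, so that $\alpha=\sqrt\lambda$, and let $S$ be the set of symmetric matrices of $\Omega_0$. Then $A$-harmonic functions are real parts of $\lambda^{-1/2}$-quasiregular maps. Astala's theorem \cite{Astala} (see also \cite{LN} and \cite[Chapters~13 and~16]{AIM}) gives
\[
\Big(\fint_{B_{2R}}|\nabla u|^q\Big)^{\frac1q}\le C(\lambda,q)(\nabla u)_{4R}\qquad\text{for }2\le q<\frac2{1-\sqrt\lambda}.
\]
For $u$ as in \eqref{eq:Hp}, it follows that $\fint_{B_R}(\nabla u)_1^q\lesssim1$ and that $(\nabla u)_1\lesssim R^{2/q}$ on $B_R$. Hence $H_p(R)\lesssim R^{2p/q-2}$ for $p\ge q$. Letting $q$ tend to its upper bound, we obtain $\gamma(p)=(p(1-\sqrt\lambda)-2)_+$. This gives the formula for $p_*(\beta)$.

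\step{6} The mixed derivative in the plane.

\noindent Apply Step~2 with $R_n=2^n$, $w_n=nR_n^{-\beta}$ and $A_0=\sqrt\lambda\,\Id$. Let $A_n$ equal $A_\circ(\cdot-z_\pm)$ on the two discs $B_{R_n}(z_\pm)$, where $z_\pm=\pm2R_ne_1$, and $A_0$ elsewhere. For each of the resulting discs $B_{R_n}(z)$ in the kept balls, set
\[
T(x):=z+(|x-z|/R_n)^{\sqrt\lambda-1}(x-z)\qquad\text{for }x\in B_{R_n}(z),
\]
and let $T(x):=x$ outside these discs. Then $T$ is a quasiconformal map of the plane, and $A=\sqrt\lambda\,\det(DT)\,DT^{-1}(DT^{-1})^*$. After the change of variables $T$, the equation has constant coefficients. The finite-energy solution of $-\nabla\cdot A\nabla u=\nabla\cdot\zeta$, for $\zeta$ smooth and compactly supported, is therefore represented by
\[
G_0(x,y):=-\frac1{2\pi\sqrt\lambda}\log|T(x)-T(y)|.
\]
The gradients of the solutions with mass $\mu$ converge in $L^2$ to $\nabla u$ as $\mu\downarrow0$. Hence $\nabla\nabla G_\mu\to\nabla\nabla G_0$ in distributions off the diagonal. By lower semicontinuity and Fatou's lemma, \eqref{eq:A2} would imply the same bound for $G_0$.

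Let $x_n:=4R_ne_1$. With probability $\gtrsim w_nR_n^{-2}$, a kept ball of type $n$ has its left disc centered in $B_1$. Its right disc is then centered in $B_1(x_n)$. On this event, for $x\in B_1(x_n)$ and $y\in B_1$, we have $|T(x)-T(y)|\le6R_n$, and the singular values of $DT(x)$ and $DT(y)$ are $\gtrsim R_n^{1-\sqrt\lambda}$. Both singular values of $\nabla^2\log|\cdot|$ equal $|\cdot|^{-2}$, so that $(\nabla\nabla G_0)_1(x_n,0)\gtrsim R_n^{2(1-\sqrt\lambda)-2}$. For $p\ge p_*(\beta)$ we conclude that
\[
|x_n|^p\expec{(\nabla\nabla G_0)_1(x_n,0)^{\frac p2}}\gtrsim nR_n^{p(1-\sqrt\lambda)-2-\beta}\ge n.
\]
Thus \eqref{eq:A2} fails. \qed

\section{Proofs of the auxiliary results}

\subsection{Proof of Lemma~\ref{lem:step}}

By scaling we may take $Q$ to be a unit cube. There is $K_0=K_0(d,\lambda)$ such that $|\nabla u|+|\nabla^2u|\le K_0$ on $2Q$ whenever $M\in\calM$ and $u$ is $M$-harmonic in $3Q$ with $\|\nabla u\|_Q\le1$. Set $K_1:=6\sqrt dK_0/\lambda$. Note that $3Q'\subset2Q$ for every child $Q'$.

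\step{1} Compactness.

\noindent Suppose that $M_n\to M$ and $\calE(3Q,M_n;A_n)\to0$. Let $u_n$ be $A_n$-harmonic with $u_n\rightharpoonup u$ in $H^1(3Q)$. Choose almost optimal $(\psi_i,\sigma_i)$ for $E(3Q,M_n^*;A_n^*)$, and set
\[
q_i:=A_n^*(e_i+\nabla\psi_i)-M_n^*e_i-\nabla\cdot\sigma_i .
\]
Then $\psi_i$, $\sigma_i$ and $q_i$ tend to $0$ in $L^2(3Q)$ as $n\uparrow\infty$. For $\zeta\in C_c^\infty(3Q)$, the equation for $u_n$ and the skew-symmetry of $\sigma_i$ give
\[
\int\zeta\,e_i\cdot(A_n-M_n)\nabla u_n=\int\zeta\,q_i\cdot\nabla u_n+\psi_i\nabla\zeta\cdot A_n\nabla u_n-(\sigma_i\nabla\zeta)\cdot\nabla u_n\ \longrightarrow\ 0.
\]
Hence $A_n\nabla u_n\rightharpoonup M\nabla u$ in $L^2(3Q)$, and $u$ is $M$-harmonic. Testing with $\zeta u_n$ and using the strong convergence of $u_n$ in $L^2$, we also get
\[
\int\zeta\,\nabla u_n\cdot A_n\nabla u_n\ \longrightarrow\ \int\zeta\,\nabla u\cdot M\nabla u.
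\]
The densities are non-negative and the limit is absolutely continuous. The energies therefore converge on every cube contained in $2Q$.

\step{2} Conclusion.

\noindent If the lemma is false, one of the four inequalities fails along a sequence as in Step~1. For \eqref{eq:s1}--\eqref{eq:s3} we may fix the child $Q'$ and normalize $u_n$ by $\|\nabla u_n\|_Q=1$ and zero mean. Then $[\nabla u_n]_{Q'}\to[\nabla u]_{Q'}$, which has norm at most $K_0<K_1$. By the convergence of energies,
\[
\limsup_n\|\nabla u_n\|_{Q'}\le\lambda^{-1}\|\nabla u\|_{Q'}\le\lambda^{-1}|[\nabla u]_{Q'}|+\frac{K_1}{2b}.
\]
By Jensen's inequality,
\[
\lim_n[\nabla u_n\cdot A_n\nabla u_n]_{Q'}=[\nabla u\cdot M\nabla u]_{Q'}\ge[\nabla u]_{Q'}\cdot M[\nabla u]_{Q'}.
\]
So \eqref{eq:s1}--\eqref{eq:s3} hold for large $n$. For \eqref{eq:s4}, take for $u_n$ the harmonic coordinate of $A_n$ in a unit direction that converges to some $e$. The limit $u$ is $M$-harmonic with boundary values $e\cdot x$, so $u=e\cdot x$, and the left-hand side of \eqref{eq:s4} tends to $0$. In each case we reach a contradiction. \qed

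\subsection{Proof of Lemma~\ref{lem:corr}}

Let $\mathcal C$ be the set of random variables of the form
\[
f\Big(\int\chi_1:A,\dots,\int\chi_n:A\Big),
\]
with $f$ smooth and $\chi_j$ smooth compactly supported matrix fields. This set consists of observables, is invariant under translations, and is dense in $L^2(\Omega)$. We identify $\psi\in\mathcal C$ with the smooth field $x\mapsto\psi(A(\cdot+x))$, whose derivatives again belong to $\mathcal C$.

Let $V_{\rm pot}$ be the closure in $L^2(\Omega)^d$ of $\{\nabla\psi:\psi\in\mathcal C\}$. Let $V_{\rm sol}$ be the closure of the set of fields $\nabla\cdot\sigma$, with $\sigma$ skew-symmetric and entries in $\mathcal C$. A stationary field orthogonal to both spaces is curl free and divergence free. It is then translation invariant, and hence constant by ergodicity. This gives the usual orthogonal decomposition $L^2(\Omega)^d=\R^d\oplus V_{\rm pot}\oplus V_{\rm sol}$; see \cite[Chapter~7]{JKO}.

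By the Lax--Milgram lemma, for each $\xi$ there is $V_\xi\in V_{\rm pot}$ with $A(\xi+V_\xi)\perp V_{\rm pot}$. The homogenized matrix is defined by $\bar A\xi=\expec{A(\xi+V_\xi)}$, and that of $A^*$ is $\bar A^*$. From
\[
\lambda|\xi|^2\le\lambda\expec{|\xi+V_\xi|^2}\le\xi\cdot\bar A\xi\le|\xi|\expec{|\xi+V_\xi|^2}^{\frac12}
\]
we deduce that $\bar A\in\calM$. Moreover $A(\xi+V_\xi)-\bar A\xi\in V_{\rm sol}$. We can therefore choose $\psi_i$ and skew-symmetric $\sigma_i$, with entries in $\mathcal C$, for which
\[
q_i:=A(e_i+\nabla\psi_i)-\bar Ae_i-\nabla\cdot\sigma_i
\]
is arbitrarily small in $L^2(\Omega)$. We do the same for $A^*$, with residuals $q_i^*$.

Set $F:=C_d\fint_{B_1}\sum_i(|q_i|^2+|q_i^*|^2)$, where $C_d$ is a large dimensional constant. This is an observable, and we may arrange that $\expec F\le\kappa^2$. The fields $\psi_i$, $\nabla\psi_i$ and $\sigma_i$ are bounded uniformly in $A$. Replacing $A$ by $A'$ while keeping these fields changes the residual by $(A'-A)(e_i+\nabla\psi_i)$. Using them as competitors in the definition of $\calE$ yields \eqref{eq:corr}. \qed

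\subsection{Proof of Lemma~\ref{lem:sup}}

We approximate harmonic functions by a finite-dimensional space, as in \cite{BH}. Fix $\gamma''\in(\gamma(p),\gamma')$, so that $H_p(R)\lesssim R^{\gamma''}$. For $R\ge1$ and $x\in B_R$, let $y_R(x)$ be the supremum of $(\nabla u)_1(x)$ over all $A$-harmonic $u$ in $B_{8R}$ with $(\nabla u)_{8R}\le1$. Let $\mathcal T(R)$ be the supremum of $(\fint_{B_R}y_R^p)^{1/p}$ over all $S$-valued fields. Clearly $\mathcal T(R)\lesssim1$ for $R\le4$.

Let $R>4$, and let $X$ be the Hilbert space of $A$-harmonic functions in $B_{8R}$ modulo constants, with norm $(\nabla u)_{8R}$. For small $\theta>0$, cover $B_{5R}$ by a grid of cubes of side $\theta R$ contained in $B_{8R}$. Let $X_0$ be the subspace of functions that have the same mean on all these cubes. Its codimension is $n\lesssim\theta^{-d}$. By the inequalities of Poincar\'e and Caccioppoli,
\[
(\nabla w)_{4R}\lesssim\theta(\nabla w)_{8R}\qquad\text{for }w\in X_0 .
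\]
Let $u_1,\dots,u_n$ be an orthonormal basis of $X_0^\perp$. Every $u$ in the unit ball of $X$ can be written $u=\sum_ja_ju_j+w$ with $|a_j|\le1$ and $(\nabla w)_{4R}\lesssim\theta$. We estimate each $u_j$ by \eqref{eq:Hp}. To estimate $w$, we cover $B_R$ by boundedly many balls $B_{R/4}(z)$ with $z\in B_R$, and note that $B_{2R}(z)\subset B_{4R}$. This gives
\[
\mathcal T(R)\le C\theta^{-d}H_p(R)^{\frac1p}+C\theta\,\mathcal T(R/4).
\]
Choosing $C\theta\le\frac12$ and iterating, we obtain $\mathcal T(R)^p\lesssim R^{\gamma''}$.

If $x\in B_{R/16}(z)$, then $B_{R/2}(z)\subset B_R(x)$. It follows that the $p$-th power of $\sup_u(\nabla u)_1(x)/(\nabla u)_R(x)$ has average $\lesssim R^{\gamma''}$ over every ball of radius at least $R/16$. (For $R\le16$ this is trivial.) The class of $S$-valued fields is invariant under dilations and transposition. The same bound therefore holds, with $(r_2/r_1)^{\gamma''}$, for any pair of radii $r_1\le r_2$, and also for $A^*$. Finally, $\calY(x;1,2r)$ is bounded by a constant times the sum of these suprema over the $O(\log^2(2+r))$ dyadic pairs $r_1\le r_2\le2r$. Since $\gamma''<\gamma'$, the lemma follows. \qed

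\subsection{Proof of Lemma~\ref{lem:examples}}

Let $F$ be an observable and $X_R:=\fint_{B_R}F(A(\cdot+x))\,dx$.

(i) By \cite[Lemma~3.8]{GM}, (LSI) with correlation length $\ell$ implies for all $q\ge1$ that
\[
\expec{|X_R-\expec{X_R}|^{2q}}\lesssim\expec{\Big(\int\big(\mathrm{osc}_{A|_{B_{2\ell}(z)}}X_R\big)^2dz\Big)^q},
\]
where the oscillation is taken over all modifications of $A$ in $B_{2\ell}(z)$. This oscillation is $O(R^{-d})$ and vanishes for $|z|>R+L+2\ell$. The right-hand side is thus $O(R^{-dq})$, and Chebyshev's inequality gives $(\mathrm D_\infty)$.

(ii) The function $F$ is continuous on the hull, on which translations act in a uniquely ergodic way. So $X_R\to\expec F$ uniformly, and the probability in Definition~\ref{def:D} vanishes for large $R$.

(iii) Let $h$ belong to the Cameron--Martin space of $g$. Arguing as in \eqref{eq:CM}, we have for $R\ge L$
\[
|X_R(\Phi(g+h))-X_R(\Phi(g))|\lesssim(h)_{2R}\lesssim\|h\|_\calH\Big(\fint_{B_{4R}}|c|\Big)^{\frac12}.
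\]
By assumption $\fint_{B_{4R}}|c|=o(1/\log R)$. Gaussian concentration then bounds the probability in Definition~\ref{def:D} by $2\exp(-\kappa^2/(C\fint_{B_{4R}}|c|))$, which decays faster than any power of $R$. \qed

\end{document}
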